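\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,enumerate}
\usepackage{parskip}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cl}{cl}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title[Rational threefolds over the integers]{Rational threefolds over the integers and their integral points}
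\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A smooth projective scheme over $\Z$ need not have a section, even if its complex fibre is rational: there are such quadrics of dimensions five and six.
We prove that this does not happen in dimension three.
Every smooth projective threefold over $\Z$ with rational complex fibre contains a rational curve defined and parametrised over $\Q$, and hence has infinitely many integral points.
This applies in particular to all Fano threefolds with everywhere good reduction.
The proof combines Mori theory with a vanishing theorem for cycle classes of curves which remains valid at the prime two.
\end{abstract}

\maketitle

\section{Introduction}

Smooth proper schemes over $\Z$ are subject to strong restrictions.
In relative dimension zero, Minkowski's theorem leaves only copies of $\Spec\Z$.
In dimension one, $\PP^1$ is the only connected example by work of Fontaine \cite{Fo1} and Abrashkin.
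Poonen asked whether every non-empty smooth proper scheme over $\Z$ has a section.
Buzzard observed that the six-dimensional quadric attached to the lattice $E_8$ has none \cite{MO1}.
The lattice $E_7$ gives an example of dimension five, and it is an open problem how small the dimension can be \cite{MO2}.

Both quadrics become rational over $\C$.
Among surfaces with this property there is no such example, since they are rational over $\Q$.
We refer to Bernasconi, Martin and Patakfalvi \cite{BMP} for surfaces of negative Kodaira dimension over $\Z$, and to Schr\"oer \cite{Sch} for the exclusion of Enriques surfaces.
Here we settle the next dimension:
a smooth projective threefold over $\Z$ with rational complex fibre has infinitely many sections (Theorem \ref{Thm:main}).
Nothing is assumed about the fibres in positive characteristic beyond their smoothness.
If the complex fibre is only stably rational, we still obtain a zero-cycle of degree one.
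Our result does not cover fourfolds, nor surfaces and threefolds which are not stably rational over $\C$.

For rational surfaces it suffices to know that the Galois group acts trivially on the Picard group.
For threefolds, Galois representations do not suffice.
A definite quadric threefold has the same $\ell$-adic cohomology as $\PP^3$ and has points over every $\Q_p$, but it has no rational point.
The missing information is a Brauer class hidden in the \'etale cycle class of a curve.
We show that good reduction forces this class to vanish.
The essential case is the $2$-primary part at the prime $2$, where we use the $p$-adic vanishing cycles of Bloch and Kato.
Reciprocity then transfers the vanishing to the real place.

The passage from local to global points is geometric.
We apply the vanishing to surfaces inside the threefold which are birational to quadrics, so that the theorem of Hasse and Minkowski becomes available.
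Such surfaces are supplied by a single extremal contraction, apart from a few cases which can be treated directly.
In particular, we never have to work on a singular model.

Section \ref{s:prel} collects the consequences of good reduction for cohomology and Picard group.
Section \ref{s:cycle} proves the vanishing theorem and derives a rationality criterion for surfaces on the threefold.
In Section \ref{s:points} we state the main theorem and prove it by going through Mori's list of extremal contractions.

\section{Smooth projective schemes over the integers}
\label{s:prel}

This section fixes the setting.
Varieties are geometrically integral, and cohomology is \'etale unless the coefficients are coherent or the space is a manifold.
For a variety $V$ over a field we write $\bar V$ for its base change to an algebraic closure.

\begin{Definition}
A variety $X$ over $\Q$ has \emph{everywhere good reduction} if it is the generic fibre of a smooth projective scheme $\XX$ over $\Z$.
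An \emph{integral point} is a section of $\XX\to\Spec\Z$.
\end{Definition}

By properness we have $\XX(\Z)=X(\Q)$.

\begin{Example}
\label{Ex:quadrics}
An even positive-definite lattice $L$ carries the integral quadratic form $\frac12(x,x)$.
This defines a projective quadric over $\Z$ without real points.
\begin{enumerate}
\item
For $L=E_7$ and $L=E_8$ the quadric is smooth over $\Z$.
\item
For $L=D_5$ it is a threefold which is smooth over $\Z[\frac12]$.
\end{enumerate}
\end{Example}

From now on we make the following

\textbf{Assumption:}
$X$ is a threefold with everywhere good reduction, and $X_\C$ is stably rational.

We fix a smooth projective model $\XX$ and put
\[
N=\Pic(\bar X),\qquad N^\vee=\Hom(N,\Z),\qquad \rho=\mathop{\rm rank} N.
\]
A one-cycle $Z$ on $X$, over any extension of $\Q$, defines a class $[Z]\in N^\vee$ by intersection with divisors.

\subsection{Cohomology}
\label{ss:coh}

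The threefold $X_\C$ is unirational.
Hence it is simply connected and has no holomorphic forms of positive degree.
In particular $\chi(\OO_X)=1$.
Stable rationality also implies that $H^3(X(\C),\Z)$ is torsion-free and that $\Br(\bar X)=0$ \cite{AM}.

By Fontaine \cite{Fo2} and Abrashkin \cite{Ab}, a variety over $\Q$ with everywhere good reduction has $h^{i,j}=0$ whenever $i\neq j$ and $i+j\leq 3$.
Thus $b_3(X)=0$.
With Poincar\'e duality we obtain
\begin{equation}
\label{eq:coh}
H^{\rm odd}(X(\C),\Z)=0,\qquad H^2(X(\C),\Z)=N,\qquad H^4(X(\C),\Z)=N^\vee,
\end{equation}
and these groups are torsion-free.

\begin{Lemma}
\label{Lem:Pic}
The Galois group of $\Q$ acts trivially on $N$.
Moreover $X(\Q_p)\neq\emptyset$ for every prime $p$, and $\Pic(X)=N$.
\end{Lemma}

\begin{proof}
The action on $N$ has finite image.
It is unramified at each $p$, since $N$ embeds into $H^2(\bar X,\Z_\ell(1))$ for any $\ell\neq p$.
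Hence it is trivial by Minkowski's theorem.
The Lefschetz trace formula now gives
\[
\#\XX(\F_p)=1+\rho p+\rho p^2+p^3>0,
\]
and these points lift by Hensel's lemma.
The obstruction to descending an element of $N$ to $\Pic(X)$ is a class in $\Br(\Q)$ which vanishes wherever $X$ has a local point.
By the reciprocity law, a class in $\Br(\Q)$ which vanishes at all finite places is zero.
\end{proof}

\subsection{The fibre at two}

Let $X_0=\XX_{\F_2}$.
We do not know whether $\bar X_0$ is stably rational, but it inherits the following properties.

\begin{Lemma}
\label{Lem:two}
We have $H^0(X_0,\Omega^i)=0$ for $i>0$ and $\Br(\bar X_0)=0$.
Specialisation of line bundles gives an isomorphism $N\cong\Pic(\bar X_0)$.
\end{Lemma}

\begin{proof}
A smooth projective stably rational variety has universally trivial Chow group of zero-cycles.
In a smooth projective family over a discrete valuation ring, this property passes from the geometric generic fibre to the geometric special fibre \cite[Thm.~1.14]{CTP}.
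In any characteristic it implies that there are no differential forms of positive degree \cite[Lemma 2.2]{To} and that the Brauer group is trivial \cite{ABBB}.

The kernel of Frobenius on $H^1(\bar X_0,\OO)$ is the space of locally exact global one-forms, so it is zero.
Hence $H^1(\bar X_0,\OO)$ is spanned by $H^1(\bar X_0,\Z/2)$.
This group vanishes because $\pi_1(\bar X_0)$ is a quotient of $\pi_1(\bar X)$.
By Serre duality $H^3(X_0,\OO)=0$.
Since $\chi(\OO)=1$, we infer $H^2(X_0,\OO)=0$.

Therefore line bundles on $\bar X_0$ lift uniquely to $\XX_W$, where $W$ is the ring of Witt vectors of $\bar\F_2$.
The group $\Pic(\XX_W)=\Pic(X_{W[1/2]})$ lies between $\Pic(X)$ and $N$, so it equals $N$ by Lemma \ref{Lem:Pic}.
\end{proof}

\section{Cycle classes of curves}
\label{s:cycle}

This section contains the arithmetic part of the argument.
Let $m\geq2$ be a power of two and $\Lambda=\mu_m^{\otimes2}$.
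A one-cycle $Z$ over a field $k\supset\Q$ has a class
\[
\cl(Z)\in H^4(X_k,\Lambda).
\]
Its image in $H^4(\bar X,\Lambda)=N^\vee/m$ is $[Z]$.
We want to understand $\cl(Z)$ when this image is zero.

\subsection{Brauer components}

Fix a basis $D_1,\hdots,D_\rho$ of $\Pic(X)=N$.
We use the same letters for the classes in $H^2(X_k,\mu_m)$, and we identify $H^2(k,\mu_m)$ with $\Br(k)[m]$.

\begin{Lemma}
\label{Lem:HS}
Every class in the kernel of $H^4(X_k,\Lambda)\to H^4(\bar X,\Lambda)$ can be written as
\begin{equation}
\label{eq:kappa}
c+\sum_{i=1}^\rho\kappa_i\cup D_i,\qquad c\in H^4(k,\Lambda),\quad \kappa_i\in\Br(k)[m].
\end{equation}
The $\kappa_i$ are uniquely determined.
\end{Lemma}

\begin{proof}
Consider the Hochschild--Serre spectral sequence
$E_2^{a,b}=H^a(k,H^b(\bar X,\Lambda))$.
By \eqref{eq:coh} its odd rows vanish.
Thus the kernel is an extension of $E_\infty^{2,2}$ by the image of $H^4(k,\Lambda)$.
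Every element of $E_2^{2,2}=\Br(k)[m]\otimes N$ is represented by a sum of cup products as in \eqref{eq:kappa}.
The only differential with this target starts from $E_2^{0,3}=0$, which proves uniqueness.
\end{proof}

We call the $\kappa_i$ the \emph{Brauer components} of the class.
They are a version with finite coefficients of the obstruction to Galois descent for cycles of codimension two, as studied in \cite{CTK}.

\subsection{Finite places}

\begin{Proposition}
\label{Prop:local}
Let $p$ be a prime and $Z$ a one-cycle on $X_{\Q_p}$ with $[Z]\in mN^\vee$.
Then $\cl(Z)=0$ in $H^4(X_{\Q_p},\Lambda)$.
\end{Proposition}

For odd $p$ this follows from base change.
For $p=2$ we shall separate cycle classes from Brauer components by a residue map.
The absence of differential forms on $X_0$ ensures that this map is well-defined.
Differential forms play a similar role for wild Brauer classes in the work of Bright and Newton \cite{BN}.

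\subsubsection{Proof for odd $p$}

The scheme $\XX_{\Z_p}$ is regular and projective over $\Z_p$, so its coherent sheaves have Chern classes.
For an integral curve $C\subset X_{\Q_p}$ one has $c_2(\OO_C)=-\cl(C)$.
Taking closures of the components of $Z$, we see that $\cl(Z)$ extends to a class in $H^4(\XX_{\Z_p},\Lambda)$.
Proper and smooth base change give
\[
H^4(\XX_{\Z_p},\Lambda)\cong H^4(\XX_{\F_p},\Lambda)\longrightarrow H^4(\XX_{\bar\F_p},\Lambda)\cong H^4(\bar X,\Lambda).
\]
The middle arrow is injective because $H^3(\bar X,\Lambda)=0$.
Our class maps to zero on the right, so it vanishes.
\qed

\subsubsection{Proof for $p=2$}

Let $i$ and $j$ be the inclusions of the special and the generic fibre into $\XX_{\Z_2}$.
Put $\Psi=i^*Rj_*\Lambda$, so that $H^4(X_{\Q_2},\Lambda)=H^4(X_0,\Psi)$.
Let $\nu$ be the \'etale sheaf $\OO^*/(\OO^*)^m$ on $X_0$, which is the logarithmic de Rham--Witt sheaf of degree one.
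We use the following results.
\begin{enumerate}[(a)]
\item
The sheaf $\mathcal H^2(\Psi)$ is locally generated by symbols.
There is a homomorphism $\sigma:\mathcal H^2(\Psi)\to\nu$ with $\sigma\{u,v\}=0$ and $\sigma\{2,u\}=u|_{X_0}$ for units $u,v$ \cite[Thm.~1.4]{BK}.
\item
There is an exact sequence of sheaves on $X_0$
\[
0\to\Omega^2\to i^*R^3j_*\Z/2\to\Omega^3_{\log}\oplus\Omega^2_{\log}\to0,
\]
where $\Omega^q_{\log}\subset\Omega^q$.
This is \cite[Cor.~1.4.1]{BK} for $p=2$ and ramification index $e=1$.
In this case the filtration given there stops at $ep/(p-1)=2$.
\item
The $2$-adic \'etale Tate twist $\mathfrak T(2)$ modulo $m$ is a complex on $\XX_{\Z_2}$ which restricts to $\Lambda$ on the generic fibre and fits into a distinguished triangle
\[
i^*\mathfrak T(2)\to\tau_{\leq2}\Psi\stackrel{\sigma}{\longrightarrow}\nu[-2].
\]
Cycles of codimension two on $\XX_{\Z_2}$ have classes in $H^4(\XX_{\Z_2},\mathfrak T(2))$ which extend their classes on the generic fibre \cite[\S\S4,\,5]{Sat}.
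\end{enumerate}

\textbf{Claim:} $H^0(X_0,\mathcal H^3(\Psi))=0$.

For $m=2$ this follows from (b) and Lemma \ref{Lem:two}.
In general, (a) shows that $i^*R^2j_*\mu_m^{\otimes2}$ surjects onto $i^*R^2j_*\mu_{m/2}^{\otimes2}$.
Hence the sequence
\[
0\to i^*R^3j_*\Z/2\to i^*R^3j_*\mu_m^{\otimes2}\to i^*R^3j_*\mu_{m/2}^{\otimes2}
\]
is exact, and the claim follows by induction on $m$.

By the claim and the exact sequence
\[
H^0(X_0,\mathcal H^3(\Psi))\to H^4(X_0,\tau_{\leq2}\Psi)\to H^4(X_0,\Psi),
\]
the group $A=H^4(X_0,\tau_{\leq2}\Psi)$ is a subgroup of $H^4(X_{\Q_2},\Lambda)$.
On it $\sigma$ induces a residue map
\[
\partial:A\to H^2(X_0,\nu).
\]
Applying (c) to the closure of $Z$, we find that $\cl(Z)\in A$ and $\partial\cl(Z)=0$.

On the other hand $H^4(\Q_2,\Lambda)=0$, so Lemma \ref{Lem:HS} gives $\cl(Z)=\sum\kappa_i\cup D_i$.
By local class field theory $\kappa_i=\chi_i\cup(2)$ for an unramified character $\chi_i\in H^1(\F_2,\Z/m)$.
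Each $D_i$ extends to a line bundle on $\XX_{\Z_2}$.
The Kummer classes of $2$ and of $D_i$ therefore come from $\tau_{\leq1}i^*Rj_*\mu_m$, and $\chi_i$ comes from $\tau_{\leq0}i^*Rj_*\Z/m$.
So the product of the three classes lies in $A$.
If $(u_{ab})$ is a cocycle of units defining $D_i$, then the image of this product in $H^2(X_0,\mathcal H^2(\Psi))$ is $\chi_i\cup(\{2,u_{ab}\})$, up to a universal sign.
By (a) we obtain
\begin{equation}
\label{eq:res}
0=\partial\cl(Z)=\pm\sum\chi_i\cup D_i|_{X_0}\quad\text{in }H^2(X_0,\nu).
\end{equation}
The group $H^1(\bar X_0,\nu)$ is an extension of $\Br(\bar X_0)[m]$ by $\Pic(\bar X_0)/m$.
By Lemma \ref{Lem:two} it equals $N/m$, with trivial Galois action.
Since $\F_2$ has cohomological dimension one, cup product gives an injection
\[
H^1(\F_2,\Z/m)\otimes N=H^1(\F_2,H^1(\bar X_0,\nu))\hookrightarrow H^2(X_0,\nu).
\]
Thus \eqref{eq:res} forces all $\chi_i$ to vanish, and $\cl(Z)=0$.
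\qed

\subsection{The real place}

\begin{Proposition}
\label{Prop:real}
The restriction $H^4(X_\R,\Z/2)\to H^4(X_\C,\Z/2)=N^\vee/2$ is surjective.
\end{Proposition}

\begin{proof}
Let $\gamma\in N^\vee$.
By the Hodge index theorem, the intersections of the $D_i$ with an ample class span a subgroup of finite index in $N^\vee$.
Hence there is a one-cycle $Z$ over $\Q$ with $[Z]=mn\gamma$, where $m\geq2$ is a power of two and $n$ is odd.

Write $\cl(Z)\in H^4(X,\Lambda)$ in the form \eqref{eq:kappa}.
By Proposition \ref{Prop:local} and the uniqueness in Lemma \ref{Lem:HS}, each $\kappa_i\in\Br(\Q)$ vanishes at all finite places.
So $\kappa_i=0$ by reciprocity, and $\cl(Z)=c$ comes from the base field.

Over $\R$ the Galois action on $\mu_{2m}^{\otimes2}$ is trivial, and the map $H^4(\R,\Z/2m)\to H^4(\R,\Z/m)$ is surjective.
Choose a lift $\tilde c$ of $c$, and let $\tilde z$ be the cycle class of $Z$ in $H^4(X_\R,\Z/2m)$.
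Then $\tilde z-\tilde c$ vanishes modulo $m$.
Hence it is the image of a class $\xi\in H^4(X_\R,\Z/2)$ under $\Z/2\hookrightarrow\Z/2m$.
Over $\C$ this says that $m\xi=mn\gamma$ in $N^\vee/2m$.
Therefore $\xi$ restricts to $\gamma$ modulo two.
\end{proof}

\subsection{Surfaces on the threefold}

We now apply the two propositions to surfaces whose class is not divisible by two.
The parity argument over $\R$ is standard (cf.~\cite{BW}).

\begin{Lemma}
\label{Lem:surface}
Let $S\subset X$ be a surface over $\Q$ whose class does not lie in $2N$, and let $\tilde S\to S$ be a projective resolution of singularities.
\begin{enumerate}[(i)]
\item
The surface $\tilde S$ has a real point.
\item
For each prime $p$, the quaternion division algebra over $\Q_p$ does not split over the function field of $S_{\Q_p}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $g:\tilde S\to X$ be the natural map.

$(i)$
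Choose $\gamma\in N^\vee$ with $\gamma(S)$ odd, and lift it to $\xi\in H^4(X_\R,\Z/2)$ by Proposition \ref{Prop:real}.
Then $g^*\xi$ has non-zero image in $H^4(\tilde S(\C),\Z/2)$.
Suppose that $\tilde S(\R)=\emptyset$.
Then $H^4(\tilde S_\R,\Z/2)$ is the top cohomology of the quotient manifold of $\tilde S(\C)$ by complex conjugation.
A double covering induces the zero map on top cohomology modulo two, so we have a contradiction.

$(ii)$
Let $\kappa\in\Br(\Q_p)[2]$ be non-zero, and suppose that it splits over the function field.
Then it vanishes in $\Br(\tilde S_{\Q_p})$, because $\tilde S$ is smooth.
By the Kummer sequence, its image in $H^2(\tilde S_{\Q_p},\mu_2)$ is the class of a divisor $L$.
The projection formula gives
\[
\cl(g_*L)=\kappa\cup S\quad\text{in }H^4(X_{\Q_p},\Z/2).
\]
The right-hand side vanishes over $\bar\Q_p$, so $[g_*L]\in2N^\vee$.
By Proposition \ref{Prop:local} we get $\kappa\cup S=0$.
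Since $S\notin2N$, this contradicts the uniqueness in Lemma \ref{Lem:HS}.
\end{proof}

There are very ample classes outside $2N$.
Applying $(i)$ to a smooth surface in such a class and using Lemma \ref{Lem:Pic}, we obtain

\begin{Corollary}
\label{Cor:local}
The threefold $X$ has points over all completions of $\Q$.
\end{Corollary}

The next consequence is our source of global points.
Quadric surfaces are allowed to be cones here, so that the product of a smooth conic with $\PP^1$ is birational to a quadric.

\begin{Corollary}
\label{Cor:quadric}
Let $S\subset X$ be a surface which is birational over $\Q$ to a quadric in $\PP^3$.
If the class of $S$ does not lie in $2N$, then $S$ is rational over $\Q$.
\end{Corollary}

\begin{proof}
The quadric is given by a non-degenerate form $q$ in three or four variables.
By Lemma \ref{Lem:surface} $(i)$, the real points are Zariski dense on $S$, so $q$ is isotropic over $\R$.
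If $q$ were anisotropic over $\Q_p$, it would be similar to a subform of the norm form of the quaternion division algebra.
This algebra would then split over the function field of the quadric, contrary to $(ii)$.
By Hasse--Minkowski the quadric has a smooth rational point, and we can project from it.
\end{proof}

\begin{Remark}
The quadric of Example \ref{Ex:quadrics} (2) satisfies \eqref{eq:coh}, Lemma \ref{Lem:Pic}, and Proposition \ref{Prop:local} for all odd $p$.
Since it has no real point, the conclusion of Proposition \ref{Prop:local} must fail for it at $p=2$.
So the argument at this prime cannot be dispensed with.
\end{Remark}

\section{Integral points}
\label{s:points}

We can now prove our main result.

\begin{Theorem}
\label{Thm:main}
Let $\XX$ be a smooth projective scheme over $\Z$ whose generic fibre $X$ is a threefold.
\begin{enumerate}[(i)]
\item
If $X_\C$ is rational, then there is a non-constant morphism $\PP^1_\Q\to X$.
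In particular, $\XX(\Z)$ is infinite.
\item
If $X_\C$ is stably rational, then $X$ has a zero-cycle of degree one.
The conclusion of $(i)$ holds unless $X$ is a conic bundle over a rational surface $B$ with discriminant curve $\Delta$ such that $|4K_B+\Delta|\neq\emptyset$.
\end{enumerate}
\end{Theorem}

Since $\bar X$ is uniruled, it has a $K_X$-negative extremal ray.
By Lemma \ref{Lem:Pic}, a supporting divisor of the ray is defined over $\Q$, and so is its contraction
\[
f:X\to B.
\]
According to Mori \cite[Thms.~3.3, 3.5]{Mo}, the morphism $f$ is a divisorial contraction, a conic bundle, a del Pezzo fibration, or a constant map.
We treat these cases in turn, assuming only that $X_\C$ is stably rational.
To produce a rational curve, it is enough to find a surface on $X$ which is rational over $\Q$.

\subsection{Divisorial contractions}
\label{ss:div}

Let $E$ be the exceptional divisor.
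Over $\bar\Q$ there are the following possibilities.
\begin{enumerate}
\item
$E\cong\PP^2$ with normal bundle of degree $-1$ or $-2$.
\item
$E$ is a smooth quadric or a quadric cone, embedded into $\PP^3$ by $\OO_E(-E)$.
\item
$B$ is smooth, and $f$ is the blow-up of a smooth irreducible curve $C$.
\end{enumerate}
In the first case $E$ is a Severi--Brauer surface with a line bundle of degree prime to three.
Hence $E\cong\PP^2_\Q$.

In the second case $E$ is a quadric over $\Q$.
In the third case $C$ has genus zero because $b_3(X)=0$, so $E$ is birational to the product of a conic with $\PP^1$.
In both cases $\bar E$ contains a curve $\ell$ with $E\cdot\ell=-1$.
Thus $E\notin2N$, and $E$ is rational over $\Q$ by Corollary \ref{Cor:quadric}.

\subsection{Conic bundles}
\label{ss:conic}

Now $B$ is a smooth surface, and $\bar B$ is rational.
The threefold $X$ is the zero locus of a ternary quadratic form in a projective bundle over $B$.
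Its discriminant curve $\Delta$ has at most nodes.
The fibres over smooth points of $\Delta$ are line pairs, and those over nodes are double lines \cite[Prop.~1.2]{Be}.
Since $f$ is extremal, the pre-image of every irreducible curve on $\bar B$ is irreducible, and $f^*\Pic(\bar B)$ is saturated in $N$.

The Galois action on $\Pic(\bar B)$ is trivial, and $B$ has points everywhere locally by Corollary \ref{Cor:local}.
Hence $\Pic(B)=\Pic(\bar B)$, and all $(-1)$-curves are defined over $\Q$.
After contracting such curves we arrive at a form of $\PP^2$ or of a Hirzebruch surface on which all line bundles are defined over $\Q$.
It follows that $B$ is rational over $\Q$.

\begin{Lemma}
\label{Lem:Delta}
Every irreducible component $\Gamma$ of $\bar\Delta$ satisfies $(K_B+\Delta)\cdot\Gamma=0$.
\end{Lemma}

\begin{proof}
Adding up the Euler numbers of the fibres gives
\[
e(X)=2e(B)+e(\Delta\setminus\mathop{\rm Sing}\Delta)=2e(B)-(K_B+\Delta)\cdot\Delta.
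\]
On the other hand $b_3(X)=0$ and $b_2(X)=b_2(B)+1$, so $e(X)=2e(B)$.
Hence $(K_B+\Delta)\cdot\Delta=0$.
It remains to see that
\[
(K_B+\Delta)\cdot\Gamma=2p_a(\Gamma)-2+\Gamma\cdot(\Delta-\Gamma)
\]
is never negative.
This is clear unless $\Gamma\cong\PP^1$.
In that case the lines in the fibres over $\Gamma$ define an irreducible double cover of $\Gamma$, branched only at nodes of $\Delta$.
So $\Gamma$ meets the other components at least twice.
\end{proof}

\begin{Lemma}
\label{Lem:curve}
Assume that $|4K_B+\Delta|=\emptyset$.
Then there is a curve $C\cong\PP^1_\Q$ on $B$ whose class is primitive in $\Pic(B)$ and which satisfies $\Delta\cdot C\leq3$.
\end{Lemma}

\begin{proof}
We first check that $M=4K_B+\Delta$ is not nef.
This is clear if $\Delta=0$.
Otherwise suppose that $M$ is nef.
The class $M-K_B=\frac14(3M+\Delta)$ then has positive degree for any polarisation, so $h^2(M)=0$.
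Moreover $M\cdot(M-K_B)\geq0$.
Riemann--Roch gives $h^0(M)\geq1$, a contradiction.

By the cone theorem for the klt pair $(\bar B,\frac14\Delta)$, there is a contractible extremal ray on which $M$ is negative.
We distinguish three cases.

Suppose that the ray is spanned by a curve $C$ with $C^2<0$.
If $C\not\subset\Delta$, then $K_B\cdot C<0$.
If $C\subset\Delta$, then $M\cdot C=3K_B\cdot C$ by Lemma \ref{Lem:Delta}, so again $K_B\cdot C<0$.
Thus $C$ is a $(-1)$-curve, and $M\cdot C<0$ says that $\Delta\cdot C\leq3$.

Suppose that $\bar B=\PP^2$.
By Lemma \ref{Lem:Delta} the degree of $\Delta$ is $0$ or $3$, and we take for $C$ a line over $\Q$.

Finally suppose that $\bar B$ is a Hirzebruch surface with fibre $F$ and a section $\Sigma$ with $\Sigma^2=-n\leq0$.
The class $G=\Sigma+\frac n2F$ satisfies $G^2=0$, $G\cdot F=1$ and $K_B=-2G-2F$.
Write $\Delta=aG+bF$ with $a\in\Z$ and $b\in\frac12\Z$.
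The equation $(K_B+\Delta)\cdot\Delta=0$ becomes $(a-1)(2b-2)=2$.
So $\Delta\cdot F=a\leq3$, and we take for $C$ a fibre over $\Q$.

In each case $C$ is a smooth curve of genus zero over $\Q$ with primitive class.
Since $\Pic(B)$ is unimodular, $C$ carries a line bundle of degree one.
Hence $C\cong\PP^1_\Q$.
\end{proof}

\begin{Proposition}
\label{Prop:conic}
If $|4K_B+\Delta|=\emptyset$, then $X$ contains a surface which is rational over $\Q$.
\end{Proposition}

\begin{proof}
Take $C$ as in Lemma \ref{Lem:curve} and put $S=f^{-1}(C)$.
This surface is geometrically integral, and its class is primitive in $N$.
By Corollary \ref{Cor:quadric} it suffices to show that $S$ is rational or birational to a quadric over $\Q$.

If $C\subset\Delta$, then $C$ meets the other components in exactly two points by Lemma \ref{Lem:Delta}.
The double cover $\tilde C\to C$ parametrising the lines in the fibres therefore has genus zero, and $S$ is birational to $\tilde C\times\PP^1$.

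If $C\not\subset\Delta$, then $S$ is defined by a generically non-degenerate quadratic form on a sum of three line bundles on $\PP^1$, with values in a line bundle.
Its matrix has entries of degrees $\frac12(d_i+d_j)$, where $d_1\leq d_2\leq d_3$ are integers of the same parity and
\[
d_1+d_2+d_3=\Delta\cdot C\leq3.
\]
If $d_1<0$, the first diagonal entry vanishes.
Then $S\to C$ has a section and $S$ is rational.
Otherwise $(d_1,d_2,d_3)$ is one of
\[
(0,0,0),\qquad(0,0,2),\qquad(1,1,1).
\]
Let $t$ be an affine coordinate on $C$, and let $(x:y:z)$ be coordinates on the fibres.
In the first two cases, setting $z=1$ leaves an equation of degree two in $x,y,t$.
In the last case the equation is linear in $t$, so $S$ is birational to $\PP^2$.
\end{proof}

\subsection{Del Pezzo fibrations}
\label{ss:dP}

Here $B$ is a curve of genus zero with points everywhere locally, so $B\cong\PP^1$.
All fibres of $f$ are geometrically integral \cite[Thm.~3.5]{Mo}.
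Let $d$ denote their anticanonical degree.

If $d=1$, the base point of the anticanonical pencil on the generic fibre gives a section $\PP^1\to X$.

Suppose that $d\geq5$.
If a smooth projective variety with points everywhere locally is fibred over $\PP^1$ with geometrically integral fibres, then some smooth fibre over a rational point has points everywhere locally \cite{Sk}.
Del Pezzo surfaces of degree at least five satisfy the Hasse principle, and they are rational as soon as they have a point \cite{MT}.
Thus Corollary \ref{Cor:local} provides a fibre which is rational over $\Q$.

\begin{Lemma}
The degrees $d=2,3,4$ do not occur.
\end{Lemma}

\begin{proof}
We work over $\C$ and compute the Euler number in two ways.
Let $F$ be a fibre.
Put $T=T_X-f^*T_{\PP^1}$ in the Grothendieck group, and let $H=c_1(T)$.
Then $H^2\cdot F=d$ and $c_2(T)\cdot F=12-d$.
We have $e(X)=6$ because $\rho=2$ and $b_3=0$, and $c_1(X)c_2(X)=24$ because $\chi(\OO_X)=1$.
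From $c(T_X)=c(T)(1+2F)$ we deduce
\begin{equation}
\label{eq:c3}
c_3(T)=2d-18,\qquad H\cdot c_2(T)=0.
\end{equation}
The sum $p_3$ of the cubes of the Chern roots of $T$ therefore satisfies $p_3=H^3+3c_3(T)$.

Write $f_*\OO(H)=\bigoplus_{i=0}^d\OO(-a_i)$ and $a=\sum a_i$.
Let $P\to\PP^1$ be the associated projective bundle, whose tautological class we also denote by $H$.
On $P$ one has $H^{d+1}=-a$ and $H^d\cdot F=1$, and
\[
T_{P/\PP^1}=\sum\OO(H+a_iF)-\OO.
\]
The anticanonical system of an integral Gorenstein del Pezzo surface of degree $4$, $3$ or $2$ presents it as an intersection of two quadrics, a cubic surface or a double plane, respectively (\cite{HiW}, \cite{Re}; see also \cite{Co}).
These descriptions hold relatively over $\PP^1$, and the twists are determined by $c_1(T)=H$:
\begin{itemize}
\item
for $d=4$, $X\subset P$ is an intersection of divisors of classes $2H+b_1F$ and $2H+b_2F$ with $b_1+b_2=a$;
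\item
for $d=3$, $X\subset P$ is a divisor of class $3H+aF$;
\item
for $d=2$, $X$ is a double cover of $P$ with branch class $2R$, where $R=2H+aF$.
\end{itemize}
In the first two cases $T$ is $T_{P/\PP^1}$ minus the normal bundle.
In the third case $T=T_{P/\PP^1}+\OO(R)-\OO(2R)$.
This gives the following intersection numbers on $X$:
\[
\begin{array}{cccc}
\hline
d & H^3 & p_3 & c_3(T)\\
\hline
4 & -2a & -14a & -4a\\
3 & -2a & -26a & -8a\\
2 & -2a & -56a & -18a\\
\hline
\end{array}
\]
By \eqref{eq:c3} the last column must equal $-10$, $-12$ and $-14$, respectively.
This is impossible for $a\in\Z$.
\end{proof}

\subsection{Fano threefolds}
\label{ss:Fano}

Finally let $B$ be a point.
Then $N$ is generated by an ample class $H$, which is defined over $\Q$.
There are four types of Fano threefolds with $\rho=1$ and $b_3=0$ \cite[\S12.2]{IP}:
the space $\PP^3$, the quadric, the quintic del Pezzo threefold $V_5$, and the threefolds $V_{22}$ with $K_X=-H$ and $H^3=22$.

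For the first three types, take a smooth member of $|H|$ over $\Q$.
It is a plane, a quadric or a del Pezzo surface of degree five.
The quadric is rational by Corollary \ref{Cor:quadric}, and quintic del Pezzo surfaces are rational over any field \cite{MT}.

For $V_{22}$ we use conics, following the approach of Kuznetsov and Prokhorov to Fano threefolds over non-closed fields \cite{KP}.
We need two geometric facts.
\begin{enumerate}[(a)]
\item
The Hilbert scheme of conics on $\bar X$ is isomorphic to $\PP^2$, and the general conic is smooth \cite{KPS}.
\item
Blow up a general conic, with exceptional divisor $E$.
Then $|H-2E|$ defines a birational map onto a smooth quadric $Q\subset\PP^4$.
This map is a flop followed by the inverse of the blow-up of a smooth rational sextic $\Gamma\subset Q$.
The flopping curves come from lines or conics on $\bar X$ (\cite{Ta}, \cite[\S4.4]{IP}).
\end{enumerate}

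\begin{Lemma}
If $X$ has type $V_{22}$, then $X$ is rational over $\Q$.
\end{Lemma}

\begin{proof}
Let $Y$ be the Hilbert scheme of conics on $X$.
By (a) it is a Severi--Brauer surface over $\Q$.
We pull back the cycle $H^2$ to the universal conic and push it forward to $Y$.
This gives a line bundle $L$ on $Y$.
Its degree on a complete one-parameter family of conics is the degree of the two-cycle swept out by the family.

Over $\bar\Q$, let $D$ be the exceptional divisor over $\Gamma$ in (b).
Comparing canonical classes gives $-H+E=-3(H-2E)+D$, so $D=2H-5E$.
The flopped curves have degree at most two on $Q$, so none of them dominates $\Gamma$.
Hence a general fibre $\ell$ of $D\to\Gamma$ avoids them.
From $(H-2E)\cdot\ell=0$ and $(H-E)\cdot\ell=1$ we get $H\cdot\ell=2$.
Thus $\Gamma$ parametrises a family of conics on $\bar X$ which sweeps out a divisor of class $2H$ exactly once.
So $L$ has degree $2H^3=44$ on this family.

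It follows that the degree of $L$ on $\bar Y=\PP^2$ divides $44$.
Since it is prime to three, we have $Y\cong\PP^2_\Q$.
We may therefore choose the general conic in (b) over $\Q$.
Then $X$ is birational over $\Q$ to a smooth quadric.
By Corollary \ref{Cor:local} this quadric has points everywhere locally, so it is rational by Hasse--Minkowski.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:main}}

In \ref{ss:div}--\ref{ss:Fano} we have found a non-constant morphism $\PP^1_\Q\to X$ in every case, except when $f$ is a conic bundle with $|4K_B+\Delta|\neq\emptyset$.
By a theorem of Sarkisov \cite{Sar}, the total space of such an extremal conic bundle is not rational over $\C$.
This proves $(i)$ and the second assertion of $(ii)$.

It remains to find a zero-cycle of degree one in the exceptional case.
Here $X$ is birational to a conic bundle over $\PP^2_\Q$.
For such varieties the Brauer--Manin obstruction is the only obstruction to the existence of a zero-cycle of degree one \cite{HW}.
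We have $\Br(\bar X)=0$ by \ref{ss:coh} and $H^1(\Q,N)=0$ by Lemma \ref{Lem:Pic}.
Hence every class in $\Br(X)$ comes from $\Br(\Q)$.
Since $X$ has points everywhere locally, there is no obstruction.
\qed

By the classification of complex Fano threefolds, those with $b_3=0$ are all rational \cite[Ch.~12]{IP}.
Together with the theorem of Fontaine and Abrashkin, we obtain

\begin{Corollary}
Every Fano threefold over $\Q$ with everywhere good reduction has infinitely many rational points.
\end{Corollary}

Here the fibres in positive characteristic are not required to be Fano varieties.

\begin{Remark}
The definite quadric threefold of Example \ref{Ex:quadrics} (2) has bad reduction only at $2$.
By Theorem \ref{Thm:main}, no smooth projective variety birational to it has everywhere good reduction.
Among smooth projective schemes over $\Z$ with rational complex fibre, the smallest dimension of one without a section is either four or five.
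We do not know which.
\end{Remark}

\end{document}
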